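\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sys}{\mathcal{S}}
\newcommand{\Bad}{C_{\mathrm{bad}}}
\DeclareMathOperator{\Post}{Post}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\eff}{eff}

\title{Periodic Inductive Invariants for VAS Beyond Semilinear Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Semilinear inductive invariants witness non-reachability in vector addition systems (VAS). Bizi\`ere, Leroux and Sutre showed that they can be chosen periodic when the VAS is periodic, and later that they exist for branching VAS. Both theorems concern finitely many actions and semilinear targets.

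We lift both restrictions. On the side of systems, the theorems extend to every \emph{polyhedral} expansion of Presburger arithmetic, for instance B\"uchi arithmetic. Definable systems with infinitely many actions, branching, or grammar control have definable inductive invariants, and periodic ones if they are periodic. The hypothesis cannot be dropped: with Fibonacci numbers in place of powers of two, reachability is undecidable. On the side of targets, we determine exactly the sets for which periodic semilinear invariants always exist. They are the sets on which no Presburger function is both unbounded and $O(\sqrt{|x|})$.
\end{abstract}

\section{Introduction}

A vector addition system (VAS) moves a point of $\N^d$ by adding vectors from a finite set of actions. Mayr and Kosaraju proved its reachability problem decidable by decomposing runs~\cite{Mayr,Kosaraju}. Leroux found a proof of another kind: whenever a semilinear target is unreachable, some semilinear inductive invariant avoids it~\cite{Leroux}.

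Bizi\`ere, Leroux and Sutre refined this theorem in~\cite{BLSa}. If the reachability set is periodic, that is, a submonoid of $\N^d$, then the invariant can be chosen periodic too. They conjectured that branching VAS (BVAS) and grammar-controlled VAS (GVAS) also have semilinear invariants. They proved the first conjecture in~\cite{BLSb}, and that result contains the periodic theorem. Reachability for GVAS is decidable by a different method~\cite{GKM}.

These theorems are about semilinear data. Infinite sets of actions serve as tools in~\cite{GCL,BLSb}, and targets that are themselves VAS reachability sets are covered by~\cite{GRE}. In each case the sets involved have good semilinear approximations. The powers of two do not, and semilinear invariants no longer suffice when they occur in the actions (Example~\ref{ex:powers}). Two questions follow. If a system is described in a richer logic, does that logic contain its invariants? And if the system is an ordinary VAS, for which targets do semilinear invariants suffice?

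\medskip
\noindent\textbf{Our contributions}
\begin{itemize}
\item[(i)] We introduce polyhedral expansions of Presburger arithmetic. They include B\"uchi arithmetic in any base and all its reducts. In each of them, definable monotone systems have definable inductive invariants, periodic if the system is periodic (Theorem~\ref{thm:main}). Monotone systems include VAS, BVAS and GVAS with infinitely many actions, and the target need not be definable. The Presburger case contains the theorems of~\cite{BLSa,BLSb} and the GVAS statement conjectured in~\cite{BLSa}.
\item[(ii)] We characterize the targets for which the theorems of~\cite{BLSa,BLSb} hold with semilinear invariants (Theorem~\ref{thm:targets}).
\item[(iii)] We show that (i) does not extend to all automata-based logics: actions defined from the Fibonacci numbers make reachability undecidable (Theorem~\ref{thm:fib}).
\end{itemize}

The proof of (i) uses no earlier reachability theorem. It cannot rely on amalgamation of runs, which fails for the powers of two, but it borrows several ideas. Pumping at both ends of a run comes from~\cite{Mayr,Kosaraju}, and induction on the space spanned by cycles from~\cite{LS}. Following one branch of a derivation whose side premises are reachable is the viewpoint of~\cite{BLSb}, whose attractors and face stripping are close in spirit to Section~\ref{sec:construction}. Our tame sets play the role of the almost semilinear sets of~\cite{Leroux} and the asymptotic overapproximations of~\cite{GCL}. Proposition~\ref{prop:cone} plays the role of the wide tree theorem of~\cite{GKM}; like~\cite{BLSc}, it applies Kruskal's theorem to derivations.

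\section{Example}

\begin{example}\label{ex:powers}
Take the initial configuration $0\in\N^4$ and the actions $(1,0,2^n,0)$ and $(0,1,0,2^n)$ for $n\in\N$. This system is periodic and avoids $\Bad=\{(1,1,x,y)\mid x<y<2x\}$. A semilinear inductive invariant contains $(1,0,x,0)$ for some $x>0$ that is not a power of two, so it meets $\Bad$. There is, however, a periodic invariant that avoids $\Bad$ and is definable from the actions. It consists of the sums of at most two actions and the vectors $v$ with $v_1+v_2\ge3$.
\end{example}

\begin{example}
Let $B_\alpha=\{(n,\lfloor n^\alpha\rfloor)\mid n\in\N\}$ with $\alpha>1$. If $\alpha<2$, Theorem~\ref{thm:targets} shows that every periodic VAS avoiding $B_\alpha$, possibly with auxiliary counters, has a periodic semilinear invariant avoiding it. This fails for $\alpha\ge2$: a VAS can compute $\{(x,y)\mid y<x^2\}$, and no semilinear set separates that set from $B_\alpha$.
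\end{example}

\section{Preliminaries}\label{sec:prelim}

\subsection{Cones and Well-Quasi-Orders}

We write $|x|$ for the maximum norm. A set $X$ \emph{lies near} $Y$ if the distance to $Y$ is bounded on $X$. A \emph{form} is a linear form with integer coefficients. Cones are real and convex. A cone is \emph{rational polyhedral} if it is generated by finitely many integer vectors or, equivalently, defined by finitely many inequalities $\ell\ge0$ with $\ell$ a form. Dickson's lemma, applied to the values of these forms, gives the following.

\begin{lemma}\label{lem:dickson}
If $X\subseteq\Z^m$ lies near a rational polyhedral cone $K$, then the relation $y-x\in K$ is a well-quasi-order (wqo) on $X$.
\end{lemma}

We also use Kruskal's theorem~\cite{Kruskal}: finite ordered trees labelled in a wqo are well-quasi-ordered by embedding. When comparable labels have equal arity, an embedding $h$ sends each node $\nu$ to a node with a larger or equal label, and the $j$th child of $\nu$ into the subtree of the $j$th child of $h(\nu)$.

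\subsection{Polyhedral Structures}

A \emph{structure} is an expansion of $(\Z,+,<)$ by at most countably many relations. \emph{Definable} means first-order definable in it. The sets definable in $(\Z,+,<)$ are the \emph{semilinear}, or \emph{Presburger}, sets.

A structure is \emph{linearly bounded} if every definable $f\colon\N\to\N$ is $O(n)$. In that case, for each definable relation $Y$, every $x$ in the projection of $Y$ has a witness $(x,y)\in Y$ with $|y|=O(1+|x|)$. To see this, let $f(n)$ be the largest norm of a smallest witness for $|x|\le n$.

A \emph{chain} $G$ is a sequence of \emph{levels} $G_0\supseteq G_1\supseteq\cdots$ in $\Z^m$ such that $\{(x,n)\mid x\in G_n\}$ is definable. A \emph{short sequence} of $G$ consists of points $x_i\in G_{n_i}$ with $n_i\to\infty$ and $|x_i|=O(n_i)$. In a linearly bounded structure, every chain with non-empty levels has a short sequence. The limits of the vectors $x_i/n_i$ along short sequences are the \emph{directions} of $G$, and $\con(G)$ is the closed cone they generate. For an arbitrary set $X$, its directions and $\con(X)$ are defined by taking all levels equal to $X$.

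\begin{definition}
A structure is \emph{polyhedral} if it is linearly bounded and, for every chain $G$, the cone $\con(G)$ is rational polyhedral and some level of $G$ lies near it.
\end{definition}

This property passes to reducts. \emph{B\"uchi arithmetic} in base $k\ge2$ is the structure whose definable sets are the $k$-automatic ones, those recognized by finite automata reading signs and base-$k$ digits. Its theory is decidable~\cite{BHMV}. The next result adapts the convex hull theorem of Finkel and Leroux~\cite{FL} to chains. It is proved in Appendix~\ref{app:buchi}.

\begin{proposition}\label{prop:buchi}
B\"uchi arithmetic is polyhedral. Hence so is Presburger arithmetic.
\end{proposition}

\subsection{Vector Addition Systems}

A \emph{$d$-VAS} has a finite set $A\subseteq\Z^d$ of actions and a semilinear initial set $C_0\subseteq\N^d$. An \emph{inductive invariant} is a set $I\subseteq\N^d$ containing $C_0$ and $(I+A)\cap\N^d$. A \emph{BVAS} has a second finite set $A_2$, and its invariants must also contain $(I+I+A_2)\cap\N^d$. The \emph{reachability set} is the least inductive invariant. A set is \emph{periodic} if it contains $0$ and is closed under addition. A system is periodic, or \emph{avoids} a set, if its reachability set is periodic, or disjoint from that set.

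\begin{theorem}[\cite{BLSa,BLSb}]\label{thm:BLS}
A VAS or BVAS that avoids a semilinear set $\Bad$ has a semilinear inductive invariant disjoint from $\Bad$. If it is periodic, the invariant can be chosen periodic.
\end{theorem}

\section{Monotone Systems}

Let $Q$ be a non-empty finite set of states, coded by integers, and let $M=\N^d\times\Z^e$. The first $d$ coordinates are \emph{counters} and the others are \emph{registers}. The set of \emph{configurations} is $\Omega=Q\times M$. Differences, norms and forms refer to the vector part of a configuration, and $x+c$ has the same state as $x$.

A \emph{monotone system} $\Sys=(C_0,T_1,T_2)$ has initial configurations $C_0\subseteq\Omega$, unary rules $T_1\subseteq\Omega^2$ and binary rules $T_2\subseteq\Omega^3$ such that, for all $c,c'\in M$,
\begin{align*}
(x,y)\in T_1&\implies(x+c,\,y+c)\in T_1,\\
(x,z,y)\in T_2&\implies(x+c,\,z+c',\,y+c+c')\in T_2.
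\end{align*}
Here $x,z$ are the \emph{premises} and $y$ is the \emph{conclusion}. We assume without loss of generality that $T_2$ is symmetric in its premises. The system is \emph{unary} if $T_2=\emptyset$, and \emph{definable} if $C_0,T_1,T_2$ are. The set $\Post(X)$ consists of $C_0$ and the conclusions of rules whose premises are in $X$. An \emph{inductive invariant} is a set $I$ with $\Post(I)\subseteq I$. The least one is the reachability set $R$, which is the set of roots of finite derivation trees.

Write $x\preceq y$ if $y\in x+M$. This is a wqo, so upward-closed sets have finite bases. In particular, upward-closed and downward-closed sets are semilinear.

\subsection{Branching VAS and Grammar VAS}

VAS and BVAS, even with infinite sets of actions, are monotone systems with one state. GVAS fit as well. An inductive relational invariant of a GVAS~\cite{BLSa} assigns to each nonterminal $X$ a relation on $\N^d$ that is closed under adding pairs $(v,v)$ with $v\in\N^d$. This relation contains $(a^-,a^+)$, the negative and positive parts of $a$, for each production $X\to a$. It contains the composition of the relations of $Y$ and $Z$ for each production $X\to YZ$.

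Take the nonterminals as states and $M=\N^{2d}$. The first two requirements are expressed by $T_1$ and $C_0$. The third is expressed by the binary rules
\[
\bigl(Y(y_1,y_2),\ Z(z_1,z_2),\ X(y_1+u,\,z_2+v)\bigr)\qquad(u,v\in\N^d,\ y_2+u=z_1+v).
\]
They are monotone: if $(p,q)$ is added to the first premise, add $q$ to $v$; if it is added to the second, add $p$ to $u$. The inductive invariants of this system are exactly the inductive relational invariants.

\subsection{Periodic Definable Inductive Invariants}

Given a structure, call a set $B$ \emph{admissible} if no definable function with values in $\N$ is both unbounded on $B$ and $o(|x|)$ on $B$. Every set $B$ definable in a linearly bounded expansion of the structure is admissible. Indeed, if $f$ is unbounded on $B$, there are $x_n\in B$ with $f(x_n)\ge n$ and $|x_n|=O(n)$.

\begin{theorem}\label{thm:main}
Let $\Sys$ be a monotone system definable in a polyhedral structure, and let $\Bad$ be admissible. Then $\Sys$ avoids $\Bad$ if and only if it has a definable inductive invariant disjoint from $\Bad$. If $\Sys$ has one state and is periodic, the invariant can be chosen periodic.
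\end{theorem}

\begin{corollary}
If $\Sys$ and $\Bad$ are $k$-automatic, it is decidable whether $\Sys$ avoids $\Bad$. When it does, this is witnessed by an inductive invariant definable in $(\Z,+,<,C_0,T_1,T_2)$, which can be chosen periodic if $\Sys$ is periodic.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} to this reduct of B\"uchi arithmetic. For decidability, enumerate derivations and formulas in parallel.
\end{proof}

For ordinary VAS and BVAS we find the exact range of targets. The vector $c$ below fixes the final values of auxiliary counters.

\begin{theorem}\label{thm:targets}
For every set $B\subseteq\N^d$, the following are equivalent.
\begin{itemize}
\item[(i)] No Presburger function $\N^d\to\N$ is both unbounded on $B$ and $O(\sqrt{|x|})$ on $B$.
\item[(ii)] For all $m$ and $c\in\N^m$, every periodic $(d+m)$-VAS that avoids $B\times\{c\}$ has a periodic semilinear inductive invariant disjoint from $B\times\{c\}$.
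\item[(iii)] For all $m$ and $c\in\N^m$, every $(d+m)$-BVAS that avoids $B\times\{c\}$ has a semilinear inductive invariant disjoint from $B\times\{c\}$.
\end{itemize}
\end{theorem}

Finally, linear boundedness alone is not enough in Theorem~\ref{thm:main}. Let $F_n$ denote the Fibonacci numbers.

\begin{theorem}\label{thm:fib}
Reachability of a configuration is undecidable for unary monotone systems definable in $(\Z,+,<,\{F_n\mid n\ge0\})$. Consequently, the conclusion of Theorem~\ref{thm:main} fails in every structure with a decidable theory that defines the Fibonacci numbers. One such structure is linearly bounded.
\end{theorem}

\section{Geometry of Reachability Sets}

In this section and the next, a polyhedral structure is fixed.

\subsection{Tame Sets}

A chain is \emph{inner} to a set $X$ if each of its short sequences has a term in $X$. Since subsequences of short sequences are short, almost all terms are then in $X$. A sequence \emph{enters} a chain if each level contains almost all of its terms.

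\begin{definition}
A set $X\subseteq\Z^m$ is \emph{tame} if every sequence in $X$ has a subsequence that enters a chain inner to $X$. A monotone system is tame if $C_0,T_1,T_2$ are.
\end{definition}

For example, $\{(x,y)\in\N^2\mid y\le2^x\}$ is tame. A sequence in it has a subsequence that is constant or enters the inner chain $\{(x,y)\in\N^2\mid x\ge n\}$.

\begin{lemma}\label{lem:closure}
Definable sets are tame. Finite unions, finite intersections, products and projections of tame sets are tame.
\end{lemma}
\begin{proof}
For a definable set, use the constant chain. Unions are immediate. For an intersection or a product, extract a subsequence twice and intersect or multiply the two chains level by level. For a projection, lift the sequence, extract, and project the chain. The projected chain is inner because its short sequences lift to short sequences, by linear boundedness.
\end{proof}

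\begin{lemma}\label{lem:cover}
Let $X$ be tame, and choose one level of each chain inner to $X$. Then finitely many of the chosen levels cover $X$.
\end{lemma}
\begin{proof}
There are countably many chains. If the claim fails, pick $x_i\in X$ outside the first $i$ chosen levels. No subsequence of $(x_i)$ enters an inner chain.
\end{proof}

\begin{lemma}\label{lem:tamecone}
If $X$ is tame, then $\con(X)$ is rational polyhedral and $X$ lies near it.
\end{lemma}
\begin{proof}
For each inner chain $G$ we have $\con(G)\subseteq\con(X)$, and we choose a level lying near $\con(G)$. By Lemma~\ref{lem:cover}, $X$ lies near a finite sum of such cones. That sum is closed, so it contains all directions of $X$ and equals $\con(X)$.
\end{proof}

\begin{lemma}\label{lem:separation}
Let $X$ be tame, and let $B$ be a tame or admissible set disjoint from $X$. Then some definable set contains $X$ and is disjoint from $B$.
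\end{lemma}
\begin{proof}
By Lemma~\ref{lem:cover}, it suffices to show that each chain $G$ inner to $X$ has a level disjoint from $B$. Suppose instead that there is $b_n\in G_n\cap B$ for every $n$.

If $B$ is tame, a subsequence of $(b_n)$ enters a chain $H$ inner to $B$. The chain $(G_n\cap H_n)$ has non-empty levels, so it has a short sequence. Almost all its terms are in $X\cap B$, a contradiction.

If $B$ is admissible, let $f(x)$ be the largest $n\le|x|$ with $x\in G_n$, or $0$ if there is none. A point lying in all levels of $G$ belongs to $X$. Hence $|b_n|\to\infty$, and $f$ is unbounded on $B$. So there are $x_i\in B$ with $f(x_i)\to\infty$ and $|x_i|=O(f(x_i))$. They form a short sequence of $G$ outside $X$, a contradiction.
\end{proof}

For $Z\subseteq\Omega$, write $x\to_Zy$ if $(x,y)\in T_1$ or $(x,z,y)\in T_2$ for some $z\in Z$.

\begin{lemma}\label{lem:margin}
Let $\Sys$ and $X\subseteq\Omega$ be tame.
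\begin{enumerate}
\item If a definable relation $E$ contains $\to_X$, then it contains $\to_Z$ for some definable $Z\supseteq X$.
\item If a definable set $S$ contains $\Post(X)$, then it contains $\Post(Z)$ for some definable $Z\supseteq X$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), separate $X$ from the tame set $\{z\mid\exists(x,y)\notin E,\ (x,z,y)\in T_2\}$. For (2), take a definable $X'\supseteq X$ disjoint from the tame set $\{x\mid\exists y\notin S,\ x\to_Xy\}$. Apply (1) to $E=\{(x,y)\mid x\in X'\Rightarrow y\in S\}$, and intersect the result with $X'$.
\end{proof}

\subsection{Cycles and Long Runs}

A \emph{step} is a pair in the relation $\to_R$, which we write $\to$. Every reachable configuration is reached from $C_0$ by steps, and $R$ is closed under steps. A set is \emph{forward closed} if no step leaves it, and \emph{backward closed} if no step enters it.

The \emph{effect} of a step $x\to y$ is $y-x$. A \emph{path} $\sigma$ is a finite sequence of steps whose states match; their vectors need not match. Its effect $\eff(\sigma)$ is the sum of their effects. By monotonicity, a path can be fired from every configuration in its first state whose counters are large enough. A \emph{cycle} is a path that ends in its first state. The effects of cycles generate a group $\Lambda$, a real vector space $V$, and a closed cone $K$, called the \emph{cycle cone}.

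The system is \emph{connected} if there is a path $\sigma_{pq}$ from each state $p$ to each state $q$. Assume this in the rest of the section. Every path can then be closed into a cycle, so the effects of paths lie near $K$. For $x$ in state $p$ and $y$ in state $q$, let
\[
\Delta(x,y)=y-x-\eff(\sigma_{pq}).
\]
Write $x\equiv y$ if $\Delta(x,y)\in\Lambda$. This is a semilinear equivalence relation containing $\to$. The \emph{depth} of $v\in V$ in a cone $K'\subseteq V$ is its distance to $V\setminus K'$, possibly infinite.

Let $\ell$ be a form that is non-negative on $K$, and fix a state $q_0$. For $x$ in state $q$, put $\hat\ell(x)=\ell(x)-\min_\sigma\ell(\eff(\sigma))$, where $\sigma$ ranges over the paths from $q_0$ to $q$. The minimum exists because effects of paths lie near $K$. The function $\hat\ell$ never decreases along a step.

Given integers $n_i\to\infty$, a sequence $(x_i)$ of configurations is \emph{forward pumpable} if for each $\eta>0$ there are $\delta>0$ and configurations $x_i'$ such that, for large $i$,
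\[
x_i\to^*x_i',\qquad|x_i'-x_i|\le\eta n_i,\qquad\text{all counters of $x_i'$ are at least }\delta n_i.
\]
It is \emph{backward pumpable} if the same holds with $x_i'\to^*x_i$.

\begin{lemma}\label{lem:crossing}
Let $(x_i)$ be forward pumpable and $(y_i)$ backward pumpable. Suppose that for some $\delta>0$ and all large $i$, we have $x_i\equiv y_i$ and $\Delta(x_i,y_i)$ has depth at least $\delta n_i$ in $K$. Suppose also that
\begin{itemize}
\item[(a)] $|y_i-x_i|=O(n_i)$, or
\item[(b)] $|y_i-x_i|=o(n_i^2)$ and the steps have finitely many effects.
\end{itemize}
Then $x_i\to^*y_i$ for infinitely many $i$.
\end{lemma}
\begin{proof}
We freely pass to subsequences and decrease $\delta$. After pumping both sequences with a small $\eta$, we may assume that all counters of $x_i$ and $y_i$ are at least $\delta n_i$, and that their states $p,q$ are constant. Put $\Delta_i=\Delta(x_i,y_i)$.

We may assume that $\Delta_i$ has depth at least $\delta n_i$ in the cone $K'$ generated by the effects $c_1,\dots,c_s$ of finitely many cycles. In case (b), cycles of length at most $|Q|$ generate $K$. In case (a), we can make $\Delta_i/n_i$ converge to a point in the relative interior of $K$. A convex set has the same relative interior as its closure, so this point is interior to a simplex of $V$ whose vertices are non-negative combinations of cycle effects. By adding cycles, we may also assume that $c_1,\dots,c_s$ generate $\Lambda$.

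Let $\kappa$ be a cycle at $p$ that visits all states. Put $N_i=\lceil\varepsilon n_i\rceil$, with $\varepsilon>0$ so small that $v_i=\Delta_i-N_i\eff(\kappa)$ has depth at least $\delta n_i/2$ in $K'$ for large $i$. Choose $t\in\N$ such that each element of $\Lambda$ of norm at most $\sum_k|c_k|$ is an integer combination of the $c_k$ with coefficients in $[-t,t]$. For large $i$, the vector $v_i-t\sum_kc_k$ lies in $K'$, so it is a non-negative real combination of linearly independent $c_k$. Round its coefficients down and express the remainder using the choice of $t$. This gives
\[
v_i=\sum_km_{ik}c_k\qquad\text{with }m_{ik}\in\N\text{ and }m_{ik}=o(n_i^2).
\]

From $x_i$, follow $\kappa$ for $N_i$ rounds, and then follow $\sigma_{pq}$. In round $r$, insert $\lfloor rm_{ik}/N_i\rfloor-\lfloor(r-1)m_{ik}/N_i\rfloor$ copies of the $k$th cycle. This ends in $y_i$. After $r$ rounds the vector is $x_i+(r/N_i)(y_i-x_i)+O(1)$, and each round has $o(n_i)$ steps. So all counters stay above $\delta n_i-o(n_i)$. Only a fixed finite set of steps is used, so all of them can be fired when $i$ is large.
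\end{proof}

\begin{lemma}\label{lem:pumping}
Suppose that $K$ is rational polyhedral. There is a chain $U^+$ of non-empty, upward-closed, forward-closed sets such that every sequence $y_i\in U^+_{n_i}$ with $n_i\to\infty$ has a backward pumpable subsequence. There is also a chain $U^-$ with the same properties after exchanging ``forward'' and ``backward''.
\end{lemma}
\begin{proof}
Let $J$ be a non-empty set of counters. Suppose that $K$ meets the open cone of vectors that are negative on $J$. Then so does a sum of cycle effects. Inserting many copies of these cycles into a cycle through all states gives, at each state $q$, a cycle $\theta_{J,q}$ whose effect is negative on $J$. If $K$ misses that open cone, separation gives a non-zero linear form $\mu_J$ that is non-negative on $K$, has non-negative coefficients, and involves only $J$. We can take integer coefficients because $K$ is rational polyhedral.

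Choose $h$ such that each $\theta_{J,q}$ can be fired backwards whenever all counters are at least $h$. Let $U$ be the set reached by steps from the configurations whose counters are all at least $h$. It is upward closed. Define
\[
U_n^+=\{y\in U\mid\hat\mu_J(y)\ge n\text{ whenever $\mu_J$ is defined}\}.
\]
These sets are non-empty, upward closed and forward closed.

Let $y_i\in U^+_{n_i}$. Pass to a subsequence on which the counters in some set $J$ are $o(n_i)$, the others are at least $\delta n_i$, and all $y_i$ lie above one element of a finite basis of $U$. If $J=\emptyset$, there is nothing to pump. Otherwise $\mu_J$ is undefined, since it would give $\hat\mu_J(y_i)=o(n_i)$. So the cycles $\theta_{J,q}$ exist. A fixed path leads backwards from $y_i$ to a configuration whose counters are at least $h$. From there, fire $\theta_{J,q}$ backwards $\lfloor\varepsilon n_i\rfloor$ times, for a small $\varepsilon>0$. The counters in $J$ grow at each iteration, the others stay above $\delta n_i/2$, and the displacement is at most a constant times $\varepsilon n_i+1$.

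Only monotonicity of $\to$ was used, so reversing all steps yields $U^-$.
\end{proof}

\subsection{The Cycle Cone}

With binary rules, $K$ depends on $R$. We need to show that $K$ is rational polyhedral before knowing that $R$ is tame.

Let $W$ be the set of configurations from which zero or more unary rules lead to a premise of a binary rule. It is upward closed. A connected system is \emph{saturated} if $C_0\subseteq W$ and every configuration is below a reachable one. Put $\mathcal O=\R_{>0}^d\times\R^e$.

\begin{lemma}\label{lem:saturated}
In a saturated system, $K$ meets $\mathcal O$ and $R$ lies near $K$. Moreover, there is $x_0\in R$ such that the constant sequence $x_0$ is forward pumpable for all $n_i\to\infty$, and $y\equiv x_0$ for all $y\in R$.
\end{lemma}
\begin{proof}
As $R\ne\emptyset$ and $C_0\subseteq W$, there is a binary rule $(x,z,y)$. Replacing $z$ by a reachable $z+c$ with large counters gives a step $x\to y+c$. It closes into a cycle with effect in $\mathcal O$. Let $x_0\in R$ be large enough to fire this cycle. Iterating the cycle pumps $x_0$, and shows that every configuration is below one reached from $x_0$.

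For each $w$ in a finite basis of $W$, fix a unary run from $w$ to a premise $z_w$ of a rule $(x_w,z_w,y_w)$. Let $a=w+c$ be initial, with $c\in M$. Then $z_w+c\in R$, so $x_w\to y_w+c$ is a step. Hence $C_0$ lies near $K$. Next, choose $c'\in M$ with $x_0\to^*z_w+c'$. Then $x_w\to y_w+c'$ is also a step, so $c'-c\in\Lambda$ and $a\equiv z_w+c\equiv z_w+c'\equiv x_0$. Both properties extend from $C_0$ to $R$ along paths.
\end{proof}

\begin{proposition}\label{prop:cone}
If a tame connected system is unary or saturated, then $K$ is rational polyhedral.
\end{proposition}
\begin{proof}
It suffices to show that the effects of steps lie near a rational polyhedral cone $K'\subseteq K$. Indeed, the effects of cycles of length at most $|Q|$ then lie near $K'$. By Lemma~\ref{lem:dickson}, $K$ is generated by $K'$ and finitely many of them.

By Lemma~\ref{lem:tamecone}, the effects of unary rules lie near the image of $\con(T_1)$ under $(x,y)\mapsto y-x$. This image is contained in $K$, since effects of steps lie near $K$. That settles the unary case. Now let the system be saturated. Fix $c_0\in\mathcal O$ in the relative interior of $K$.

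\smallskip
\emph{Step 1. If $(\xi,\zeta,\eta)$ is a direction of $T_2$, $b\in K$ and $b-\zeta\in\overline{\mathcal O}$, then $b+\eta-\xi-\zeta\in K$.}

Write the direction as $\lim(x_i,z_i,y_i)/n_i$ with constant states, and let $b'=b+\varepsilon c_0$ with $\varepsilon>0$. Then $b'$ is in the relative interior of $K$, and both $b'$ and $b'-\zeta$ are in $\mathcal O$. Since $\Lambda$ spans $V$, there are configurations $z_i'\equiv x_0$ in the state of $z_i$ with vector $n_ib'+O(1)$. They are trivially backward pumpable. By Lemma~\ref{lem:crossing}, infinitely many are reachable. For large $i$ we have $z_i'\succeq z_i$, which gives a step $x_i\to y_i+(z_i'-z_i)$. Dividing its effect by $n_i$ shows that $b'+\eta-\xi-\zeta\in K$. Let $\varepsilon\to0$.

\smallskip
\emph{Step 2. Let $N$ be the set of vectors $g$ such that, for each $b\in K\cap\mathcal O$, we have $b+tg\in K$ for all small $t>0$. Then $\overline N\cap\overline{\mathcal O}\subseteq K$.}

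Suppose that $g\in N$ and $\varepsilon c_0+g\in\mathcal O$. The segment from $\varepsilon c_0$ to $\varepsilon c_0+g$ lies in $\mathcal O$ and starts in the closed set $K$. By definition of $N$, its last point in $K$ is its endpoint. Every point of $\overline N\cap\overline{\mathcal O}$ is a limit of such points $\varepsilon c_0+g$.

\smallskip
\emph{Step 3. There is a rational polyhedral cone $P$ with $K\subseteq P\subseteq\overline N$.}

The set $N$ is a convex cone containing $K$. Define the \emph{weight} of $y\in C_0$, $(x,y)\in T_1$ and $(x,z,y)\in T_2$ to be the vector $y$, $y-x$ and $y-x-z$, respectively. Let $P_0$ be the sum of the images of $\con(C_0)$, $\con(T_1)$ and $\con(T_2)$ under these linear maps. By Lemma~\ref{lem:tamecone}, $P_0$ is rational polyhedral and the weights lie near it. The first two images are contained in $K$. Step~1, applied to small multiples of a direction of $T_2$, puts the weight of that direction in $N$. So $P_0\subseteq\overline N$.

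A \emph{context} is a finite ordered tree in which one leaf is a hole labelled by a state. Each other node carries an initial configuration or a rule, and has one child per premise, with matching state. We require that a child whose subtree has no hole be the root of a derivation of the corresponding premise. The branch from the hole to the root is then a path, whose effect is the total weight of the context. Call a context \emph{cyclic} if it is not just a hole and its root has the state of its hole. The weights of cyclic contexts are exactly the effects of non-empty cycles.

Say that one node label is below another if they have the same tuple of states and the second weight minus the first is in $P_0$. A hole label is comparable only to itself. This is a wqo by Lemma~\ref{lem:dickson}. By Kruskal's theorem, there is a finite set of cyclic contexts such that one of them embeds in any given cyclic context. Let $P\subseteq\overline N$ be generated by $P_0$ and their weights.

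We show by induction on size that each cyclic context $\tau$ has weight in $P$. Let $h$ embed a member $\sigma$ of the finite set in $\tau$. The total weight of the image of $h$ is in $P$. The remaining nodes of $\tau$ split into pieces, one directly above each node $h(\nu)$. If $\nu$ is the root of $\sigma$, the piece is $\tau$ minus the subtree at $h(\nu)$. If $\nu$ is the $j$th child of $\nu'$, it is the subtree at the $j$th child of $h(\nu')$ minus the subtree at $h(\nu)$. No piece contains the hole of $\tau$, which is in the image of $h$. Since $h$ preserves states, each non-empty piece becomes a cyclic context when a hole replaces $h(\nu)$. These contexts are smaller than $\tau$, so their weights are in $P$. As $P$ is closed, $K\subseteq P$.

\smallskip
\emph{Step 4.} Since $R$ lies near $P$, there is $\beta$ such that $\ell\ge-\beta$ on $R$ for each of the forms $\ell$ defining $P$. Let $T_2'$ be the tame set of rules $(x,z,y)\in T_2$ in which $z$ satisfies these inequalities. Every step that uses a binary rule uses one in $T_2'$. A direction $(\xi,\zeta,\eta)$ of $T_2'$ has $\zeta\in P\cap\overline{\mathcal O}\subseteq K$. Step~1 with $b=\zeta$ gives $\eta-\xi\in K$. So we can take for $K'$ the sum of the images of $\con(T_1)$ and $\con(T_2')$ under $y-x$.
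\end{proof}

\section{Construction of Definable Inductive Invariants}\label{sec:construction}

We prove the following statement, which is suited to induction.

\begin{theorem}\label{thm:tame}
The reachability set $R$ of a tame monotone system is tame, and every definable set containing $R$ contains a definable inductive invariant.
\end{theorem}

The \emph{rank} of a system is $(d,\dim V,|Q|)$, ordered lexicographically. It ignores the number of registers. We use induction on the rank twice, first for unary systems and then for all systems. Fix a tame system $\Sys$, and assume the theorem for tame systems of smaller rank, restricted to unary ones if $\Sys$ is unary.

\subsection{Settled Sets}

Call a set $D\subseteq\Omega$ \emph{settled} if there is a tame $X\subseteq R$ such that every definable $S\supseteq X$ contains a definable $I$ with $\Post(I)\cap D\subseteq I$.

Subsets of settled sets are settled. One may always take $I\subseteq D$, so $\Omega$ is settled as soon as some inductive invariant is. Taking for $S$ the complement of a point shows that $X$ contains the root of every derivation that stays in $D$. In particular, Theorem~\ref{thm:tame} says precisely that $\Omega$ is settled.

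A set is \emph{thin} if it is defined by one of the following conditions, where $b\in\N$:
\begin{enumerate}
\item a fixed counter is at most $b$;
\item $|\ell(x)|\le b$, for a fixed form $\ell$ that does not vanish on $V$;
\item the state belongs to a fixed non-empty proper subset of $Q$.
\end{enumerate}

\begin{lemma}\label{lem:layers}
Let $L_1,\dots,L_k$ be disjoint definable sets, each contained in a thin set $H_i$. If no step leads from $L_i$ to $L_j$ with $j<i$, then $L_1\cup\dots\cup L_k$ is settled.
\end{lemma}
\begin{proof}
Let $X\subseteq R$ be tame and $H$ thin. We claim that Theorem~\ref{thm:tame} applies to the operator $Y\mapsto\Post(X\cup Y)\cap H$ on subsets of $H$. This operator comes from the initial set $\Post(X)$, the unary rules $\to_X$ and the binary rules $T_2$, all restricted to $H$. These sets are tame. The least fixed point is contained in $R$, so all resulting steps are steps of $\Sys$.

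In case (1), store the bounded counter in the state, which lowers $d$. In case (3), $|Q|$ decreases and $V$ does not grow. In case (2), add to the state a tag in $\{-b,\dots,b\}$, equal to $\ell(x)$ on an initial configuration $x$. Allow a rule when the tag of its conclusion minus the tags of its premises equals $\ell(y-x)$, or $\ell(y-x-z)$ for a binary rule. This system is monotone. Its configurations with the correct tag form an inductive invariant, which we identify with $H$. Its cycles preserve the tag, so their effects lie in $V\cap\ker\ell$. In all cases the rank decreases, and the claim follows.

Put $X_0=\emptyset$. Let $X_i$ be the union of $X_{i-1}$ and the least fixed point of the operator given by $X_{i-1}$ and $H_i$. These are tame subsets of $R$. Let $S\supseteq X_k$ be definable. By Lemma~\ref{lem:margin}(1), there is a definable $S_k$ with $X_k\subseteq S_k\subseteq S$ such that $\to_{S_k}$ never leads from $L_i$ to $L_j$ with $j<i$.

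For $i=k,\dots,1$, the claim gives a definable $I_i\subseteq S_i\cap H_i$ with $\Post(X_{i-1}\cup I_i)\cap H_i\subseteq I_i$. Lemma~\ref{lem:margin}(2) then gives a definable $S_{i-1}$ with
\[
X_{i-1}\cup I_i\subseteq S_{i-1}\subseteq S_i\qquad\text{and}\qquad\Post(S_{i-1})\cap H_i\subseteq I_i.
\]
Let $I=\bigcup_i(I_i\cap L_i)\subseteq S$. An element of $\Post(I)\cap L_i$ is initial or has premises in $I_1\cup\dots\cup I_i\subseteq S_{i-1}$. So it belongs to $I_i\cap L_i\subseteq I$.
\end{proof}

If $\Sys$ is not connected, we apply this lemma to the strongly connected components of $Q$ in topological order, and $\Omega$ is settled. From now on, $\Sys$ is connected.

\begin{lemma}\label{lem:down}
A downward-closed set $D\ne\Omega$ that is forward closed or backward closed is settled.
\end{lemma}
\begin{proof}
If $D$ contained all configurations of one state, it would equal $\Omega$, by monotonicity and connectedness. For $x\in D$, let $\mathcal J(x)$ be the family of sets $J$ of counters with $x+\N^J\subseteq D$. It contains $\emptyset$, but not the set of all counters. Along steps within $D$, this family can only grow if $D$ is forward closed, and only shrink if $D$ is backward closed. So the classes on which $\mathcal J$ is constant can be ordered as in Lemma~\ref{lem:layers}.

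Let $b$ bound the counters in a finite basis of $\Omega\setminus D$. If $J\in\mathcal J(x)$ and counter $j$ of $x$ is at least $b$, then $J\cup\{j\}\in\mathcal J(x)$. Given a class, take a maximal member $J$ of its family and a counter $j\notin J$. This counter is below $b$ on the whole class, so the class lies in a thin set.
\end{proof}

The next lemma assembles the invariant. Its chains are definable uniformly in $n$, which lets us restrict the side premises before choosing a level.

\begin{lemma}\label{lem:glue}
Let $\Sigma\supseteq C_0$ be definable and forward closed. Let $U^1,\dots,U^k$ be chains with forward-closed levels such that every set $\Sigma\setminus U_n^j$ is settled. If the chain $\Gamma_n=\Sigma\cap\bigcap_jU_n^j$ is inner to $R$, then $\Omega$ is settled.
\end{lemma}
\begin{proof}
We have $R\subseteq\Sigma$. A derivation of an element of $R\setminus U_n^j$ stays in $\Sigma\setminus U_n^j$, so $R\setminus U_n^j$ is contained in a tame subset of $R$. A sequence in $R$ either enters $\Gamma$ or has infinitely many terms in one of these sets. Hence $R$ is tame.

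Let $S\supseteq R$ be definable. By Lemma~\ref{lem:margin}(1), we can shrink $S$ so that $\Sigma$ and all the sets $U_n^j$ are closed under $\to_S$. Some level $\Gamma_n$ is contained in $S$. Otherwise the chain $(\Gamma_n\setminus S)$ would have a short sequence, which would meet $R$. Fix such an $n$, and take definable sets $I_j\subseteq S$ with $\Post(I_j)\cap(\Sigma\setminus U_n^j)\subseteq I_j$. Put
\[
I=\Sigma\cap\bigcap_j\,(I_j\cup U_n^j).
\]
Each element of $I$ is in some $I_j$ or in $\Gamma_n$, so $I\subseteq S$. Let $y\in\Post(I)$. Then $y\in\Sigma$. Fix $j$. If $y$ is obtained with a premise in $U_n^j$, then $y\in U_n^j$. Otherwise $y\in\Post(I_j)$, so $y\in I_j\cup U_n^j$. Thus $I$ is an inductive invariant.
\end{proof}

Whenever $K$ is rational polyhedral, we write $K=\{v\in V\mid\ell(v)\ge0\text{ for all }\ell\in\mathcal L\}$, where $\mathcal L$ is a finite set of forms, none vanishing on $V$. There is $\delta>0$ such that $v\in V$ has depth at least $\delta n$ whenever $\ell(v)\ge n$ for all $\ell\in\mathcal L$.

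\subsection{Unary Systems}

Let $\Sys$ be unary. By Proposition~\ref{prop:cone}, $K$ is rational polyhedral, so Lemma~\ref{lem:pumping} provides $U^+$ and $U^-$.

Consider the system $\Sys^\sharp$ on pairs $(x,y)$ in which $y$ moves as in $\Sys$, while $x$ is stored in additional registers and never changes. Its initial configurations are the pairs $(x,x)$ with $x\in\Omega$. It is tame and connected, it has the rank of $\Sys$, and its reachability set is the relation $\to^*$.

We apply Lemma~\ref{lem:glue} to $\Sys^\sharp$. Let $\Sigma$ consist of the pairs in $\Omega^2$ such that
\[
x\equiv y,\qquad\hat\ell(y)\ge\hat\ell(x)\ \text{ for all }\ell\in\mathcal L,\qquad y\in U_n^-\Rightarrow x\in U_n^-\ \text{ for all }n.
\]
It is forward closed and contains the initial pairs. Take the chains of pairs in $\Omega^2$ given by
\[
y\in U_n^+,\qquad x\in U_n^-,\qquad\hat\ell(y)-\hat\ell(x)\ge n\quad(\text{one for each }\ell\in\mathcal L).
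\]
Their levels are forward closed. Within $\Sigma$, failure of the first two conditions implies $y\notin U_n^+$ and $y\notin U_n^-$, respectively. The sets so defined are settled by Lemma~\ref{lem:down}. Failure of the third bounds $|\ell(y)-\ell(x)|$, so Lemma~\ref{lem:layers} applies with $k=1$. The intersection of the chains with $\Sigma$ is inner by Lemmas~\ref{lem:pumping} and~\ref{lem:crossing}(a). Hence Theorem~\ref{thm:tame} holds for $\Sys^\sharp$.

It follows that $R$, the image of $C_0$ under $\to^*$, is tame. Let $S\supseteq R$ be definable. Take a definable $C_0'\supseteq C_0$ disjoint from the tame set $\{x\mid\exists y\notin S,\ x\to^*y\}$. Then $\{(x,y)\mid x\in C_0'\Rightarrow y\in S\}$ contains $\to^*$, so it contains a definable inductive invariant of $\Sys^\sharp$. The image of $C_0'$ under this invariant is a definable inductive invariant of $\Sys$ inside $S$. This completes the first induction.

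\subsection{Branching Systems}

We first reduce to the case $C_0\subseteq W$. Let $R'$ and $R''$ be the reachability sets of $\Sys'=(C_0\cap W,T_1,T_2)$ and $\Sys''=(C_0\setminus W,T_1,\emptyset)$. A derivation with root in $W$ stays in $W$, and binary rules have their premises in $W$. So $R=R'\cup R''$, $R\cap W\subseteq R'$ and $R''\cap W=\emptyset$. In particular, $\Sys'$ has the same steps and rank as $\Sys$. The theorem holds for the unary system $\Sys''$, and its invariants can be chosen disjoint from $W$. The union of such an invariant with an invariant of $\Sys'$ is an invariant of $\Sys$. So we may replace $\Sys$ by $\Sys'$.

By monotonicity, the downward closure of $R$ is an inductive invariant, and hence forward closed. If it is not $\Omega$, it is settled by Lemma~\ref{lem:down}, and so is $\Omega$.

Otherwise $\Sys$ is saturated, and $K$ is rational polyhedral by Proposition~\ref{prop:cone}. Take $x_0$ from Lemma~\ref{lem:saturated}. By that lemma, for $\beta$ large enough, $R$ is contained in the forward-closed set
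\[
\Sigma=\{y\mid y\equiv x_0\text{ and }\hat\ell(y)\ge-\beta\text{ for all }\ell\in\mathcal L\}.
\]
Take the chain $U^+$ and the chains $\{y\mid\hat\ell(y)\ge n\}$ for $\ell\in\mathcal L$. The complements of their levels in $\Sigma$ are settled by Lemmas~\ref{lem:down} and~\ref{lem:layers}. Their intersection with $\Sigma$ is inner by Lemmas~\ref{lem:pumping} and~\ref{lem:crossing}(a), with $x_i=x_0$. Lemma~\ref{lem:glue} completes the proof of Theorem~\ref{thm:tame}.\qed

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every inductive invariant contains $R$, which gives one direction. Conversely, suppose that $R\cap\Bad=\emptyset$. Since $R$ is tame, Lemma~\ref{lem:separation} gives a definable $S\supseteq R$ disjoint from $\Bad$. Theorem~\ref{thm:tame} gives a definable inductive invariant inside $S$. If $R$ is periodic, first add the initial configuration $0$ and all binary rules $(x,z,x+z)$. This leaves $R$ unchanged and makes every inductive invariant periodic.
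\end{proof}

\section{Limits of the Invariant Property}

\subsection{Targets of Semilinear Invariants}

\begin{proof}[Proof of Theorem~\ref{thm:targets}]
We work in Presburger arithmetic. Define \emph{strongly inner} chains and \emph{strongly tame} sets by allowing $|x_i|=o(n_i^2)$ in short sequences. Strongly tame sets are tame, and Lemma~\ref{lem:closure} holds for them with the same proof.

Consider unary systems with a strongly tame initial set whose steps have finitely many effects. Their rules are semilinear by Dickson's lemma. This class is preserved by the constructions of Lemma~\ref{lem:layers} and by passing to $\Sys^\sharp$. Run the first induction of Section~\ref{sec:construction} within this class, requiring $X$ to be strongly tame in the definition of settled sets. The only additional requirement is that the chain $\Gamma$ used for $\Sys^\sharp$ be strongly inner, and this is given by Lemma~\ref{lem:crossing}(b). So the reachability set of a VAS, with or without states, is strongly tame.

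A BVAS can generate its semilinear initial set using additional states. By~\cite{BLSc}, the reachability set of a BVAS with states is a projection of the intersection of a semilinear set with the reachability set of a VAS with states. So BVAS reachability sets are strongly tame too.

Assume (i), and let a VAS or BVAS avoid $B\times\{c\}$. Suppose that every level of a chain $G$ strongly inner to $R$ meets $B\times\{c\}$. The function $f$ in the proof of Lemma~\ref{lem:separation} is then unbounded on $B\times\{c\}$. By (i), this set contains points $x_i$ with $f(x_i)\to\infty$ and $|x_i|=o(f(x_i)^2)$. One of them is reachable, a contradiction. So each strongly inner chain has a level disjoint from $B\times\{c\}$. As in Lemma~\ref{lem:cover}, finitely many of these levels cover $R$. Theorem~\ref{thm:main}, applied to the complement of their union, gives (ii) and (iii).

Now assume that (i) fails. There are a Presburger function $f$ unbounded on $B$ and $k\in\N$ such that $f(x)^2\le k(1+|x|)$ on $B$. Then $B$ is disjoint from
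\[
Y=\{x\in\N^d\mid f(x)^2>k(1+|x|)\}.
\]
Every semilinear set containing $B$ has points $x_n$ with $f(x_n)\ge n$ and $|x_n|=O(n)$, so it meets $Y$. Hence no semilinear set contains $Y$ and avoids $B$.

Consider a VAS with states that keeps $x$ unchanged and has four more counters. Initially $x$ is arbitrary, $a=b=f(x)$, $b'=0$ and $t=k(1+|x|)+1$; this initial set is semilinear. In one round the system decrements $a$, moves some tokens from $b$ to $b'$, decrementing $t$ for each, and then moves some tokens back. In a final state it may decrement $a$, $b$ and $b'$. It can finish with these four counters at zero exactly when $x\in Y$.

Encode the states by counters. Then, as in~\cite[Section~4.2]{BLSa}, add an unchanging counter with value $1$ and replace the initial set by the monoid it generates, which is semilinear. The result is a periodic VAS with $\{x\mid(x,c)\in R\}=Y$ for a suitable $c$. It avoids $B\times\{c\}$, but no semilinear superset of $R$ does. So (ii) and (iii) fail.
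\end{proof}

\begin{remark}
For general monotone systems, $o(|x|)$ cannot be replaced by $O(|x|^\theta)$ with $\theta<1$ in the definition of admissible sets. Start from $(1,0)$, and combine $(h,t)$ and $(h',t')$ into $(h+h',t+t'+s)$ for any $0\le s\le\min(h,h')$. Reachable pairs satisfy $t\le h\log_2h$, and they include $(2^n,t)$ for all $t\le n2^{n-1}$. By quantifier elimination, no semilinear set separates them from $B=\{(2^n,n2^{n+1})\mid n\ge1\}$. Yet Presburger functions are piecewise affine, so one that is unbounded on $B$ exceeds $\varepsilon2^n$ infinitely often, for some $\varepsilon>0$.
\end{remark}

\subsection{Fibonacci Actions}

\begin{proof}[Proof of Theorem~\ref{thm:fib}]
Extend $F_n$ to all $n\in\Z$, so that $F_{-n}=(-1)^{n+1}F_n$. By Cassini's identity, the residues of $F_{n-1}$ and $F_n$ modulo $3$ determine the parity of $n$. Hence $\{(F_n,F_{1-n},F_{-n})\mid n\ge1\}$ is definable. We reduce from the problem of whether a two-counter machine, started with empty counters, halts with empty counters. The system has counters $b,c,k,s,x,y$ and registers $u,v$, and it works in two phases.

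\smallskip
\emph{First phase: an exact product.} Initially $(b,c,k)=(F_{m-2},F_{m-1},F_m)$ for some $m\ge4$, and everything else is zero. For each $n\ge1$, a rule checks that $c\ge F_n$, decrements $k$, and adds $(F_n,F_{1-n},F_{-n})$ to $(s,u,v)$. The second phase does not change $k,u,v$, and the target requires $(k,u,v)=(0,1,0)$.

A run to the target thus uses $F_m$ of these rules, with indices $n_i\le m-1$. The equation
\[
\sum_iF_{j-n_i}=F_j
\]
holds for $j=0,1$, and therefore for all $j\in\Z$. For $j=m$ there are $F_m$ positive terms, so all equal $1$ and $n_i\in\{m-1,m-2\}$. For $j=m-1$ we find that exactly $F_{m-1}$ indices equal $m-2$. Hence $s=2F_{m-1}F_{m-2}=2bc$ at the end of the phase. Conversely, this choice of indices satisfies the equation for $j=m-1,m$, and therefore for $j=0,1$.

\smallskip
\emph{Second phase: zero tests.} We use the technique of~\cite{CLLLM}. The machine is simulated on $x,y$, with $c$ updated so that $x+y+c=C$, where $C=F_{m-1}$. A zero test on $x$ decrements $b$ and runs four loops. They move tokens from $y$ to $x$, from $c$ to $y$, from $y$ to $c$, and from $x$ to $y$, and each move decrements $s$. Tests on $y$ are symmetric.

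The first two loops make at most $C-x$ moves, where $x$ is the tested value, and the last two make at most $C$. A total of $2C$ is possible exactly when $x=0$, and then $x,y,c$ are restored. Since $s=2bC$ at the start, reaching $b=s=0$ forces all tests to be correct.

After halting, the system may perform further tests on $x$, and then empties $c$ in a final state. The target is this state with all counters zero and $(u,v)=(1,0)$. If it is reachable, the machine halts with empty counters. The converse follows by taking $m$ large.

\smallskip
In a decidable structure, definable invariants would let us decide reachability by enumerating runs and formulas. This proves the second assertion. For the third, take the structure whose definable sets are those recognized by automata in the Fibonacci numeration system. It expands Presburger arithmetic and is decidable~\cite{BH}. It is linearly bounded by the pumping argument that opens Appendix~\ref{app:buchi}.
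\end{proof}

\section{Conclusion}

Periodic inductive invariants require neither finitely many actions nor semilinear data. Linear growth and rational polyhedral cones are enough, even with branching or grammar control. For ordinary VAS and BVAS, Theorem~\ref{thm:targets} gives the exact range of targets.

On the side of systems, our answer is not a characterization. Polyhedrality cannot be weakened to linear boundedness, but we do not know whether it is necessary among linearly bounded structures. The proof also gives no bound on the size of the invariants.

\appendix
\section{Proofs of Section~\ref{sec:prelim}}\label{app:buchi}

\begin{proof}[Proof of Proposition~\ref{prop:buchi}]
If an automaton with $s$ states recognizes the graph of $f$, then $f(n)$ has at most $s$ more digits than $n$. Otherwise pumping would give $n$ two images. So the structure is linearly bounded.

Let $G$ be a chain. The required property is preserved by finite unions of chains and by changes of sign, so we may assume that $G_0\subseteq\N^m$. A word $w$ of digit vectors, most significant first, has a value $[w]=(x,n)\in\N^m\times\N$. Take a deterministic automaton with $s$ states that accepts the words with $x\in G_n$, leading zeros allowed.

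Call $(u,v)$ a \emph{loop} if $v$ is non-empty and $u$ and $uv$ lead to the same state. Put $r(u,v)=[uv]-[u]=(k^{|v|}-1)[u]+[v]$. Then
\begin{equation}\label{eq:pump}
[uv^iw]=[uw]+k^{|w|}\,\frac{k^{i|v|}-1}{k^{|v|}-1}\;r(u,v).
\end{equation}
Let $uvw$ be accepted, where $(u,v)$ is a loop. We claim that the $x$-part of $r(u,v)$ is in $\con(G)$ in each of the following cases:
\begin{itemize}
\item[(a)] the $n$-part of $[u]$ is positive;
\item[(b)] the $n$-part of $[w]$ is at least $k^s$.
\end{itemize}
In case (a), the $n$-part of $r(u,v)$ is positive. So~\eqref{eq:pump} gives a short sequence whose direction is a positive multiple of the $x$-part. In case (b), at least $s$ letters follow the first non-zero $n$-digit of $w$. Hence $w=w_1v'w_2$, where $(uv^iw_1,v')$ is a loop satisfying (a) for every $i$. By~\eqref{eq:pump}, $r(uv^iw_1,v')$ is a constant vector plus $t_i\,r(u,v)$ with $t_i\to\infty$. The claim follows because $\con(G)$ is closed.

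Let $K'\subseteq\con(G)$ be generated by the finitely many $x$-parts obtained in this way with $|uv|\le2s$. Let $L$ be the set of accepted words that have $n\ge k^s$ or have a non-zero $n$-digit among their first $s$ letters. Consider a word of $L$ of length at least $2s$. If it has such a digit, factor it as $uvw$ with a loop satisfying $s\le|u|$ and $|uv|\le2s$; then (a) holds. Otherwise take a loop with $|uv|\le s$; then (b) holds. In both cases $uw\in L$, and the $x$-parts of $[uvw]$ and $[uw]$ differ by an element of $K'$.

By induction on length, $G_{k^s}$ is contained in the sum of $K'$ and a finite set. So this level lies near $K'$, every direction of $G$ is in $K'$, and $\con(G)=K'$.
\end{proof}

\end{document}
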